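# Conformal non-removability of Cremer and Siegel Julia sets and of geometrically infinite limit sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the following sets are not conformally removable: the Julia set of any rational map with a Cremer cycle, the Julia set of any quadratic polynomial with a Siegel cycle, and the limit set of any finitely generated, geometrically infinite Kleinian group. This completes the classification of removable Julia sets among quadratic polynomials that are not infinitely renormalizable, and of removable limit sets in the closure of a Bers slice. It also gives non-removable polynomial Julia sets of Hausdorff dimension less than two. Local connectivity is never assumed.

## 1. Introduction

Let $S=\widehat{\mathbb C}$. A compact set $K\subset S$ is *(conformally) removable* if every homeomorphism of $S$ that is conformal off $K$ is Möbius. The problem of deciding which Julia sets and Kleinian limit sets are removable grew out of the work of Jones [Jo] and Kahn [Ka]; see also [LM, §12.1].

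### Previous results

The following sets are known to be removable.

- Julia sets of hyperbolic, semi-hyperbolic and Collet–Eckmann polynomials [Jo, CJY, JS], and of polynomials satisfying a summability condition [GS].
- Connected Julia sets of quadratic polynomials that are not infinitely renormalizable and have only repelling cycles in $\mathbb C$ (Kahn [Ka, Theorem 1.1.6]).
- Connected Julia sets of geometrically finite polynomials (Lyubich–Merenkov–Mukherjee–Ntalampekos [LMMN]).
- Limit sets of geometrically finite groups on the boundary of a Bers slice (Luo–Mj–Mukherjee [LMM]).

In the other direction, sets of positive area are not removable, and some quadratic Julia sets have positive area [BC, AL]. Ntalampekos proved that the Sierpiński gasket and all Sierpiński carpets are non-removable [N2, N3]. He recently extended this to the residual set of any packing by domains whose boundaries pairwise meet in countable sets [N4, Theorem 1.9].

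That theorem says nothing about sets with connected complement. Nor does it apply to polynomial Julia sets, since the boundary of every bounded Fatou component lies in the boundary of the basin of infinity. To my knowledge, no polynomial Julia set of area zero, and no limit set of a totally degenerate group, was known to be non-removable.

### New results

**Theorem 1.**
(a) *The Julia set of a rational map of degree at least two with a Cremer cycle is not removable.*
(b) *The Julia set of a quadratic polynomial with a Siegel cycle is not removable.*

**Corollary 2.** *Let $P$ be a quadratic polynomial that is not infinitely renormalizable. Then $J(P)$ is removable if and only if $P$ has no irrationally indifferent cycle.*

Indeed, if there is no such cycle, then $P$ is hyperbolic, parabolic, or covered by Kahn's theorem.

In particular, for real $\theta$, the Julia set of $e^{2\pi i\theta}z+z^2$ is removable exactly when $\theta$ is rational. For almost every $\theta$ this set is locally connected and has area zero [PZ]. For $\theta$ of bounded type, such as the golden mean, it has Hausdorff dimension less than two [Mc].

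**Theorem 3.** *The limit set of a finitely generated, geometrically infinite Kleinian group is not removable.*

**Corollary 4.** *A group in the closure of a Bers slice has removable limit set if and only if it is geometrically finite.*

Here the "if" part follows from [LMM] and the removability of quasicircles. The limit sets in Theorem 3 have area zero unless they equal $S$ [Ag, CG, Ca].

Both theorems follow from one criterion. Let $K\subsetneq S$ be a continuum with more than one point. Let $U_1,U_2,\dots$ be the finitely or countably many components of $\Omega=S\setminus K$, and let $\phi_i:\mathbb D\to U_i$ be Riemann maps. For $\zeta\in\mathbb T=\partial\mathbb D$, write $\phi_i(\zeta)$ for the radial limit when it exists. An *access* of $x\in K$ is a pair $(i,\zeta)$ with $\phi_i(\zeta)=x$. A set is *polar* if it has zero outer logarithmic capacity.

**Theorem 5.** *Suppose there are polar sets $Z_i\subset\mathbb T$ such that each point of $K$ has at most one access $(i,\zeta)$ with $\zeta\notin Z_i$. Then $K$ is not removable.*

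For a Jordan curve, this hypothesis is Bishop's log-singularity of the welding [Bi].

### Sobolev removability

Call $K$ *Sobolev removable* if every continuous $u:S\to\mathbb R$ that lies in $W^{1,2}(S\setminus K)$ lies in $W^{1,2}(S)$. We use the spherical metric for these spaces. Both kinds of removability pass to compact subsets and are invariant under quasiconformal maps of $S$. Sobolev removable sets have area zero [N2, Theorem 1.3].

What we prove directly is that the sets in Theorems 1, 3 and 5 are not Sobolev removable. The conformal statements then follow from this recent result, which comes from two 2026 preprints and is not reproved here.

**Theorem R** (Ntalampekos [N4, Theorem 1.5], building on OpenAI [O, Theorem 5.1]). *A compact planar set is conformally removable if and only if it is Sobolev removable.*

### Method

The approach has a parallel in Ntalampekos's work on tangent quasicircles [N1]. There, a question about infinitely many regions is decided pair by pair. The interaction of a pair is measured by the hyperbolic length of the channel between them, rather than by their Euclidean separation. For a channel of width $f$, this length is comparable to the increment of an antiderivative $F$ of $1/f$. The uniformization problem is then decided by whether $F$ is quasisymmetric [N1, Theorem 1.5 and Proposition 4.1].

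Our argument for removability has two loosely analogous steps. Theorem 5 is the pairwise reduction. The relevant channel is now the one through which a region reaches the points where it meets another region, or itself. What matters is whether $F$ is unbounded (Lemma 7). For both Siegel disks and Kleinian groups we show that one can take $f(t)=C(1+t)$, so that $F$ only just diverges. This is the endpoint $p=-1$ of the family of channels in [N1, Example 4.2].

## 2. Capacity and channels

For open $O\subset\mathbb C$, let $\operatorname{cap}O$ be the infimum of $\|\chi\|^2_{W^{1,2}(\mathbb C)}$ over functions $0\le\chi\le1$ with $\chi=1$ a.e. on $O$. This capacity is countably subadditive. A bounded set is polar exactly when it lies in open sets of arbitrarily small capacity.

We use the quasicontinuity theorem [AH, Theorem 6.2.1]. If $v\in W^{1,2}(\mathbb C)$, there are open sets $O$ of arbitrarily small capacity such that every point outside $O$ is a Lebesgue point of $v$, and the Lebesgue values form a continuous function on $\mathbb C\setminus O$.

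Let $\phi:\mathbb D\to U\subset S$ be a Riemann map. Two disjoint pairs of points on a circle are *linked* if their points alternate. We need four classical facts; for the first two see [Po, Chapters 2 and 9].

- **(F1)** (Lindelöf) If $\phi\to x$ along a curve ending at $\zeta\in\mathbb T$, then $\phi(\zeta)=x$.
- **(F2)** (Beurling) For each $x$, the set $A_x=\{\zeta\in\mathbb T:\phi(\zeta)=x\}$ is polar.
- **(F3)** If $x\ne y$, no pair in $A_x$ is linked with a pair in $A_y$. Otherwise the images of the four radii would form two Jordan curves that meet only at $\phi(0)$ and cross there.
- **(F4)** Only countably many $A_x$ have three or more points. Indeed, by (F3), triangles inscribed in different $A_x$ have disjoint interiors.

**Lemma 6.** *Let $v\in W^{1,2}(\mathbb D)$ with $|v|\le\delta$, and let $Z\subset\mathbb T$ be polar. There are open sets $O\supset Z$ of arbitrarily small capacity such that, on $\overline{\mathbb D}\setminus O$, the map $\phi$ is defined and continuous and $v$ has a continuous representative bounded by $\delta$.*

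*Proof.* Send two points outside $U$ to $0$ and $\infty$, take a square root, and apply another Möbius map. This writes $\phi=\rho\circ\psi$, with $\rho$ rational and $\psi$ bounded and univalent. In particular $\psi\in W^{1,2}(\mathbb D)$.

Extend $\psi$ and $v$ to $W^{1,2}(\mathbb C)$, keeping $|v|\le\delta$. For $\zeta\in\mathbb T$, the value $\psi(r\zeta)$ is the mean of $\psi$ over $B(r\zeta,1-r)\subset B(\zeta,2(1-r))$. So at a Lebesgue point $\zeta$, the radial limit exists and equals the Lebesgue value. Apply quasicontinuity to $\psi$ and $v$, and add an open neighbourhood of $Z$ of small capacity. ∎

Suppose $E\subset\mathbb T$ is covered by $f(t)$ disks of radius $e^{-t}$. Then the hyperbolic unit neighbourhood of the radii ending in $E$ is a branching channel whose total width at depth $t$ is $O(f(t))$. The next lemma uses length along this channel as a test function. It is a form of the classical length–area method.

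**Lemma 7 (infinitely long channels).** *Let $f:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing, and suppose that $F(t)=\int_0^t ds/f(s)$ is unbounded. If for every $t\ge0$ the set $E\subset\mathbb T$ is covered by at most $f(t)$ disks of radius $e^{-t}$, then $E$ is polar. In particular this holds for $f(t)=C(1+t)$.*

*Proof.* Assume $E\neq\emptyset$. Put $d(z)=\operatorname{dist}(z,E)$ and
$$\chi_T=\min\Big\{1,\ \frac{F(\log^+(1/d))}{F(T)}\Big\}.$$
This Lipschitz function equals $1$ on $\{d<e^{-T}\}$ and vanishes for $|z|\ge2$. The set $\{e^{-n-1}<d\le e^{-n}\}$ has area at most $4\pi f(n)e^{-2n}$. On it, $|\nabla\chi_T|\le e^{n+1}/(f(n)F(T))$. Hence
$$\int|\nabla\chi_T|^2\le\frac{4\pi e^2}{F(T)^2}\sum_{0\le n\le T}\frac1{f(n)}\le\frac{4\pi e^2(1+F(T))}{F(T)^2}\longrightarrow0 .$$
By the Poincaré inequality, $\chi_T\to0$ in $W^{1,2}(\mathbb C)$. ∎

## 3. Proof of Theorem 5

Assume the hypothesis of Theorem 5, and write $\|\cdot\|$ for the norm of $W^{1,2}(\Omega)$. We show that every bounded function in this space can be approximated by functions continuous on all of $S$. The iteration is modelled on the proof of Tietze's extension theorem.

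**Lemma 8.** *Let $v\in W^{1,2}(\Omega)$ be real with $|v|\le\delta$, and let $\varepsilon>0$. There are $g\in C^\infty(S)$ and $r\in W^{1,2}(\Omega)$ with*
$$|g|\le\tfrac23\delta,\qquad\|r\|<\varepsilon,\qquad|v-g-r|\le\tfrac23\delta\quad\text{a.e. on }\Omega .$$

*Proof.* Choose $N$ so that the restriction of $v$ to $\bigcup_{i>N}U_i$ has norm less than $\varepsilon/2$. Put $r=v$ on these components.

Fix $i\le N$. By conformal invariance of the Dirichlet integral, $v_i=v\circ\phi_i\in W^{1,2}(\mathbb D)$. Apply Lemma 6 to $\phi_i$, $v_i$ and $Z_i$ to get an open set $O_i\supset Z_i$. Choose $0\le\chi_i\le1$ with $\chi_i=1$ a.e. on $O_i$, and put
$$r=(\chi_iv_i)\circ\phi_i^{-1}\quad\text{on }U_i .$$

We can make these choices so that $\chi_i\to0$ in $W^{1,2}(\mathbb C)$ and almost everywhere. Then
$$\nabla(\chi_iv_i)=\chi_i\nabla v_i+v_i\nabla\chi_i\longrightarrow0\quad\text{in }L^2(\mathbb D),$$
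by dominated convergence and the boundedness of $v_i$. Dominated convergence also gives $r\to0$ in $L^2(U_i)$. So we may fix the $O_i$ and $\chi_i$ so that $\|r\|<\varepsilon$.

Consider the compact space
$$Y=\bigsqcup_{i\le N}\big(\overline{\mathbb D}\setminus O_i\big).$$
The maps $\phi_i$ define a continuous map $\Phi:Y\to S$. It is injective: interior points go to distinct points of $\Omega$, and boundary points go to distinct points of $K$ because the sets $Z_i$ have been removed. Hence $\Phi$ is a homeomorphism onto a compact subset of $S$.

By Tietze's theorem there is a continuous $b:S\to[-\delta,\delta]$ with $b\circ\phi_i=v_i$ on $\overline{\mathbb D}\setminus O_i$ for all $i\le N$. Choose a smooth $g$ with $|g-b/2|\le\delta/6$. Then $|g|\le2\delta/3$.

For $i\le N$, almost everywhere on $\phi_i(\mathbb D\setminus O_i)$ we have
$$|v-r-b/2|=\big|\tfrac12-\chi_i\circ\phi_i^{-1}\big|\,|v|\le\delta/2 ,$$
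so $|v-r-g|\le2\delta/3$. Almost everywhere else in $\Omega$ we have $r=v$, so $|v-r-g|=|g|\le2\delta/3$. ∎

Let $w\in W^{1,2}(\Omega)$ be real with $|w|\le\delta$, and let $\varepsilon>0$. Starting with $w_0=w$, apply Lemma 8 repeatedly to obtain $w_{n+1}=w_n-g_n-r_n$ with
$$|w_n|\le(2/3)^n\delta,\qquad|g_n|\le(2/3)^{n+1}\delta,\qquad\|r_n\|<2^{-n-1}\varepsilon .$$
The function $u=\sum g_n$ is continuous on $S$ and equals $w-\sum r_n$ a.e. on $\Omega$. Thus $u\in W^{1,2}(\Omega)$ and $\|u-w\|<\varepsilon$.

Suppose now that $K$ is Sobolev removable. Then all these approximants belong to $W^{1,2}(S)$. Since $K$ has area zero, the norms of $W^{1,2}(S)$ and $W^{1,2}(\Omega)$ agree on their differences. Letting $\varepsilon\to0$, we conclude that every bounded $w\in W^{1,2}(\Omega)$ belongs to $W^{1,2}(S)$.

Apply this to the real and imaginary parts of
$$w=\phi_1^{-1}\ \text{ on }U_1,\qquad w=0\ \text{ on }\Omega\setminus U_1 .$$
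Then $w\in W^{1,2}(S)$ and $\bar\partial w=0$ a.e. By Weyl's lemma, $w$ agrees a.e. with a holomorphic function on $S$, which is constant. This is false on $U_1$.

Hence $K$ is not Sobolev removable, and by Theorem R it is not removable. ∎

## 4. Cremer points: proof of Theorem 1(a)

Passing to an iterate, we may assume that the rational map $R$ has a Cremer fixed point at $0$. Choose a small disk $B$ centred at $0$ such that $R$ and its local inverse are univalent near $\overline B$. Since $R$ has only finitely many non-repelling cycles, we may also assume that $0$ is the only non-repelling periodic point in $\overline B$.

By Pérez-Marco [PM] there is a continuum $K$, a *hedgehog*, with these properties:

- $0\in K\subset\overline B$, $K\cap\partial B\neq\emptyset$, $S\setminus K$ is connected, and $R(K)=K$.
- If $\phi:\mathbb D\to S\setminus K$ is a Riemann map, then $g=\phi^{-1}\circ R\circ\phi$, defined near $\mathbb T$, extends to an analytic diffeomorphism of $\mathbb T$ with irrational rotation number.

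We first check that $K\subset J(R)$. The orbit of a Fatou point in $K$ cannot converge to an attracting or parabolic cycle, or land on a Siegel centre. By Sullivan's theorem and the classification of Fatou components, its closure would therefore contain a periodic invariant circle $C\subset K$ of a rotation domain. The bounded side of $C$ lies in $K$, and hence in the Fatou set by Montel's theorem. So the rotation domain is a Siegel disk with centre in $K$, a contradiction.

Next we show that only countably many points of $K$ have two accesses. This is known [SZ], and the argument is short. Suppose $\phi(\zeta)=\phi(\zeta')=x$ with $\zeta\ne\zeta'$. By (F1),
$$\phi(g^n\zeta)=\phi(g^n\zeta')=R^n(x).$$
By Denjoy's theorem, $g|_{\mathbb T}$ is conjugate to an irrational rotation. A sufficiently small nonzero rotation carries a given pair to a pair linked with it. So $\{g^n\zeta,g^n\zeta'\}$ is linked with $\{\zeta,\zeta'\}$ for some $n\ge1$. By (F3), $R^n(x)=x$, and $R$ has only countably many periodic points.

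By (F2), the accesses of these points form a polar set. Theorem 5 shows that $K$ is not removable, so neither is $J(R)$. ∎

## 5. Siegel disks: proof of Theorem 1(b)

Let $P(z)=z^2+c$ have a Siegel cycle of period $p$. If $p>1$, then $c$ is a non-root boundary point of a hyperbolic component of period $p$. By the theory of tuning and straightening [DH, Mi], $P^p$ has a quadratic-like restriction that is hybrid equivalent to a quadratic polynomial with a Siegel fixed point. Thus $J(P)$ contains the image of that polynomial's Julia set under a quasiconformal map of $S$. It therefore suffices to treat $p=1$.

Let $\Delta$ be the Siegel disk. The Julia set $J$ is connected, and every bounded Fatou component is eventually mapped onto $\Delta$. Since $P$ is even and is injective on $\Delta$, the set $-\Delta$ is a different Fatou component.

Identify the accesses from the basin of infinity with external angles $t\in\mathbb R/\mathbb Z$. Write $x_t$ for the landing point of the ray of angle $t$, when it exists. Then $P(x_t)=x_{2t}$ and $x_{t+1/2}=-x_t$. Let $X$ be the countable set $\bigcup_{n\ge0}P^{-n}(0)$. We use the following theorem of Zakeri [Z], which does not assume local connectivity:

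*If two distinct external rays of $P$ land at the same point, then that point belongs to $X$.*

**Step 1: bounded components.** If a Jordan curve lies in the filled Julia set, then its bounded side lies in the Fatou set, by the maximum principle. This has two consequences.

(i) *At most one point is accessible from both of two given distinct bounded Fatou components.* Otherwise a crosscut in each component would form a Jordan curve whose bounded side is a connected subset of the Fatou set meeting both.

(ii) *No point $x$ has two accesses from the same bounded component.* Otherwise the images of the two radii, together with $x$, would bound a closed Jordan region meeting $J$ only at $x$. This region contains the image of a sector of $\mathbb D$. The Riemann map would then have limit $x$ on a whole arc, contrary to (F2).

**Step 2: the angles that reach $\Delta$ lie in a semicircle.** Let
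$$A=\{t:\ x_t\text{ exists},\ x_t\notin X,\ x_t\text{ is accessible from }\Delta\}.$$
Then $2A\subset A$.

If $x$ is accessible from both $\Delta$ and $-\Delta$, then so is $-x$, and (i) forces $x=0$. Hence $x_s\ne-x_t$ for all $s,t\in A$. In particular, $A$ and $A+\frac12$ are disjoint.

Two rays with angles in $A$, together with a crosscut of $\Delta$ joining their landing points, form a Jordan curve through $\infty$. Two rays with angles in $A+\frac12$ do the same with a crosscut of $-\Delta$. These two curves meet only at $\infty$, so they cannot cross there. Thus no pair in $A$ is linked with a pair in $A+\frac12$.

View $A$ as a subset of $\mathbb T$, and suppose that $0$ lies in its convex hull. Since $A$ has no antipodal pair, $0$ is interior to a triangle with vertices $a_1,a_2,a_3\in A$. These points and their antipodes occur in the cyclic order
$$a_1,\ -a_3,\ a_2,\ -a_1,\ a_3,\ -a_2.$$
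So $\{a_1,a_2\}$ is linked with $\{-a_3,-a_1\}$, a contradiction. Therefore $A$ lies in a closed semicircle $I$.

**Step 3: the channel has linear width.** The following count is the familiar one for Sturmian angles; compare [BuS]. We have $A\subset I_n$ for all $n\geq 1$, where
$$I_1=I,\qquad I_{n+1}=\{t\in I:2t\in I_n\}.$$
Doubling wraps $I$ once around the circle and identifies only its endpoints. So in passing from $I_n$ to $I_{n+1}$, lengths are halved and at most one arc is cut in two. By induction, $I_n$ is a union of at most $n$ disjoint closed arcs or points, each of length at most $2^{-n}$.

Lemma 7 applies with $f(t)=C(1+t)$, so $A$ is polar. The same bound, with a larger constant, applies to each set $\{t:2^kt\in A\}$.

**Step 4: conclusion.** For the basin of infinity put
$$Z_\infty=\{t:x_t\in X\}\cup\bigcup_{k\ge0}\{t:2^kt\in A\}.$$
For a bounded component $U_i$, let $Z_i$ consist of the accesses of points that are also accessible from another bounded component. All these sets are polar, by (F2), (i) and Step 3.

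Suppose that $x$ has two accesses outside these sets. By (ii) and the choice of the $Z_i$, they are not both from bounded components. So $x=x_t$ with $t\notin Z_\infty$, and in particular $x\notin X$. By Zakeri's theorem, the other access is from a bounded component $U$.

Choose $k$ with $P^k(U)=\Delta$. Then $P^k(x)$ is accessible from $\Delta$ and does not lie in $X$. Hence $2^kt\in A$, a contradiction. Theorem 5 now applies to $J$. ∎

## 6. Endpoints of invariant laminations

Estimates like the next one go back to Thurston and to Birman–Series [BiS]. We need linear growth, rather than merely polynomial growth, and we must allow cusps, so we give a proof.

**Lemma 9.** *Let $\Gamma$ be a Fuchsian group of finite coarea acting on $\mathbb D$. Let $\mathcal L$ be a $\Gamma$-invariant family of two-point subsets of $\mathbb T$ that are pairwise disjoint and unlinked. Then $\bigcup\mathcal L$ is polar.*

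*Proof.* Work in the upper half-plane, and write $W(s)=\{x\in\mathbb R:|x|\ge s\}\cup\{\infty\}$. Let $E$ be the set of $a\in[0,1]$ that are paired in $\mathcal L$ with a point of $W(10)$. Countably many Möbius changes of coordinate suffice to bring every ordered pair into this position. By Lemma 7, it is therefore enough to cover $E$ by $O(n)$ intervals of length $2^{-n}$ for each $n\ge1$.

For $0<r\le1$ put
$$E_r=\{a\in E:\ r\le b-a\le2r\text{ for some }b\in E\}.$$
Call a set *$r$-separated* if its points are at mutual distance at least $r$.

*Claim. There is $M$, independent of $r$, such that every $r$-separated subset of $E_r$ has at most $M$ points.*

Let $T_a(z)=a+rz$. Fix a compact neighbourhood $V$ of the identity in $PSL_2(\mathbb R)$ so small that every $h\in VV^{-1}$ moves each point of $[0,1]$ by less than $1/2$ and maps $W(9)$ into $W(3)$.

Suppose that $a,a'\in E_r$ and $\gamma\in\Gamma$ satisfy $\gamma T_aV\cap T_{a'}V\ne\emptyset$. We show that $\gamma$ lies in a finite set $\Gamma_0$ independent of $r,a,a'$.

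The map $h=T_{a'}^{-1}\gamma T_a$ belongs to $VV^{-1}$ and carries $T_a^{-1}\mathcal L$ to $T_{a'}^{-1}\mathcal L$. Either $h(0)$ or $h^{-1}(0)$ lies in $[0,1)$. Exchanging $a,a'$ and inverting $\gamma$ if necessary, assume that $h(0)\in[0,1)$.

The family $T_a^{-1}\mathcal L$ contains a pair $\{0,y\}$. The family $T_{a'}^{-1}\mathcal L$ contains pairs $\{0,y_1\}$ and $\{\beta,y_2\}$ with $1\le\beta\le2$. Here $y,y_1,y_2\in W(9/r)$.

If $h(0)=0$, then $h(y)=y_1$ by disjointness. Otherwise $0<h(0)<\beta$, and $\{h(0),h(y)\}$ is unlinked with both $\{0,y_1\}$ and $\{\beta,y_2\}$. This forces $h(y)$ to lie between $y_1$ and $y_2$ on the arc $W(3)$. In both cases $h(y)\in W(9/r)$.

Write $h=\begin{pmatrix}p&q\\ s&t\end{pmatrix}$ with determinant one. Its entries are uniformly bounded. The numbers $\xi=1/y$ and $\eta=1/h(y)$ have modulus at most $r$, and
$$s+t\xi=\eta(p+q\xi).$$
Hence $s=O(r)$. It follows that
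$$\gamma=\begin{pmatrix}1&a'\\0&1\end{pmatrix}\begin{pmatrix}p&rq\\ s/r&t\end{pmatrix}\begin{pmatrix}1&-a\\0&1\end{pmatrix}$$
and its inverse have uniformly bounded entries. Discreteness of $\Gamma$ gives the finite set $\Gamma_0$.

Now let $a_1,\dots,a_m\in E_r$ be $r$-separated. The sets $T_{a_j}V$ are disjoint, since $T_{a_k}^{-1}T_{a_j}$ translates by at least $1$ when $j\ne k$. By what we just proved, their union projects at most $|\Gamma_0|$-to-one into $\Gamma\backslash PSL_2(\mathbb R)$. Comparing Haar measures gives
$$m\operatorname{vol}(V)\le|\Gamma_0|\operatorname{vol}\big(\Gamma\backslash PSL_2(\mathbb R)\big)<\infty .$$
This proves the claim.

Choose nested sets $Q_0\subset Q_1\subset\cdots$, where $Q_n$ is a maximal $2^{-n}$-separated subset of $E$. Let $r=2^{-n}$ and $x\in Q_n\setminus Q_{n-1}$. There is $x'\in Q_{n-1}$ with $r\le|x-x'|<2r$, so $\min(x,x')\in E_r$.

Thus $x$ lies within $3r$ of a fixed maximal $r$-separated subset of $E_r$. By the claim, $|Q_n\setminus Q_{n-1}|\le7M$. Hence $|Q_n|\le2+7Mn$. Every point of $E$ is within $2^{-n}$ of $Q_n$, which gives the required cover. ∎

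## 7. Kleinian groups: proof of Theorem 3

Let $G$ be finitely generated and geometrically infinite. We may assume that $\Lambda(G)\ne S$. By Selberg's lemma we may also assume that $G$ is torsion-free. We use the following standard results.

- **(K1)** (Tameness and the structure of ends [Ag, CG, Bo, Ca].) The non-cuspidal part of $\mathbb H^3/G$ has a geometrically infinite end with a neighbourhood $\Sigma\times[0,\infty)$, where $\Sigma$ is a compact connected surface. Let $H$ be the image of $\pi_1(\Sigma)$ in $G$. The end lifts to a geometrically infinite end of the non-cuspidal part of $\mathbb H^3/H$. In particular, the lifted surfaces $\Sigma\times\{t\}$ leave every compact set, and for large $t$ they lie in the convex core of $\mathbb H^3/H$.
- **(K2)** (Ahlfors [Ah].) Let $U$ be a component of the domain of discontinuity of a non-elementary finitely generated Kleinian group $H$, and let $H_U$ be its stabilizer. Then $U/H_U$ has finite hyperbolic area, and $\partial U=\Lambda(H_U)$.
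- **(K3)** (Maskit [Ma].) For two such components, $\Lambda(H_U)\cap\Lambda(H_V)=\Lambda(H_U\cap H_V)$.

Take $H$ from (K1). It is finitely generated and non-elementary. Put $\Lambda=\Lambda(H)$ and $\Omega=S\setminus\Lambda$. Since $\Lambda\subset\Lambda(G)$, it suffices to show that Theorem 5 applies to $\Lambda$.

**Step 1: connected invariant sets.** *For every compact $C\subset\mathbb H^3\cup\Omega$ there is a nonempty, connected, $H$-invariant set $Y\subset\mathbb H^3$ disjoint from $C$.*

The intersection of $C$ with the convex hull of $\Lambda$ is compact in $\mathbb H^3$. By (K1), for large $t$ the surface $\Sigma\times\{t\}\subset\mathbb H^3/H$ lies in the convex core and misses the projection of this intersection. Let $Y$ be its full preimage. It is connected because $\pi_1(\Sigma)\to H$ is onto.

Any such $Y$ accumulates at every point of $\Lambda$. In the upper half-space model, let $\gamma$ be a Jordan curve through $\infty$ with limit points on both sides. Since $Y$ is connected, it must meet the wall
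$$\Pi_\gamma=(\gamma\cap\mathbb C)\times(0,\infty).$$

**Step 2: $\Lambda$ is connected.** Otherwise some Jordan curve $\gamma\subset\Omega$ separates $\Lambda$. Normalize so that $\infty\in\gamma$. Then $C=\Pi_\gamma\cup\gamma$ is a compact subset of $\mathbb H^3\cup\Omega$ that every such $Y$ must meet. This contradicts Step 1. In particular, all components of $\Omega$ are simply connected.

**Step 3: two distinct components $U,V$ share at most one boundary point.** Suppose that $H_U\cap H_V$ contains a loxodromic element. Normalize it as $h(z)=\lambda z$ with $|\lambda|>1$.

Core curves of the annuli $U/\langle h\rangle$ and $V/\langle h\rangle$ lift to $h$-invariant arcs from $0$ to $\infty$, one in $U$ and one in $V$. Together with $0$ and $\infty$ they form a Jordan curve $\gamma$. Each side of $\gamma$ meets both $U$ and $V$, and so contains a limit point.

The set
$$C=\overline{\Pi_\gamma}\cap\{x\in\mathbb R^3:1\le|x|\le|\lambda|\}$$
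is compact in $\mathbb H^3\cup\Omega$, and its $\langle h\rangle$-translates cover $\Pi_\gamma$. The invariant set $Y$ given by Step 1 therefore misses $\Pi_\gamma$, a contradiction.

So $H_U\cap H_V$ has no loxodromic element, and its limit set has at most one point. Now apply (K2) and (K3).

**Step 4: conclusion.** Fix a component $U_i$ with Riemann map $\phi_i$. By (K2), the Fuchsian group $\Gamma=\phi_i^{-1}H_{U_i}\phi_i$ has finite coarea.

Consider the sets $A_x=\{\zeta\in\mathbb T:\phi_i(\zeta)=x\}$ that have exactly two points. They are pairwise disjoint, they are unlinked by (F3), and $\Gamma$ permutes them by (F1). By Lemma 9 their union is polar.

Let $Z_i$ be this union together with all $A_x$ such that $|A_x|\ge3$ or $x$ lies on the boundary of another component. By (F4) and Step 3, only countably many sets have been added. By (F2), $Z_i$ is polar.

If a point of $\Lambda$ has more than one access, then all its accesses lie in the sets $Z_i$. Theorem 5 shows that $\Lambda$ is not removable, so neither is $\Lambda(G)$. ∎

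**Scope.** This paper does not classify the Julia sets of infinitely renormalizable quadratic polynomials, those of general rational maps with Siegel disks, or the limit sets of general geometrically finite groups.
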